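# The microscopic spectrum of the lattice QCD Dirac operator: a proof of chiral random matrix universality

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider $SU(N_c)$ lattice gauge theory with the Wilson action and at least three massless staggered quark fields. We prove that the Dirac eigenvalues of order $1/V$ are distributed according to chiral random matrix theory, up to one overall scale. This holds for every fixed $N_c\ge2$, at every coupling and in every dimension $d\ge3$. Each infinite volume limit is a mixture over the scale of the chGUE ($N_c\ge3$) or the chGSE ($N_c=2$). The mean square of the scale is proportional to the chiral long-range order parameter, and scale zero means that there are no such eigenvalues. Neither an effective Lagrangian nor a large $N_c$ limit is used.

&nbsp;

The chiral condensate measures the density of Dirac eigenvalues at the origin [1]. If it is nonzero, the smallest eigenvalues in a volume $V$ should be of order $1/V$ and obey the Leutwyler-Smilga sum rules [2]. It was proposed in [3] that their complete statistics is that of a random matrix. Verbaarschot [4] identified three such ensembles, gave their joint eigenvalue density and checked it against the sum rules. That a gauge theory really has this distribution remained a conjecture.

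Three kinds of support have been found since. The microscopic limit is the same for large classes of random matrices [5]. It follows from the partially quenched chiral Lagrangian, if that description is assumed [6]. It is also seen in simulations [7]. For the gauge theory itself, chiral symmetry breaking has been proved in some models at infinite coupling [8], but we know of no rigorous result on the distribution of the smallest eigenvalues.

In this letter we derive this distribution from the lattice path integral, for the two families of [4] with quarks in the fundamental representation. We show that the eigenvectors obey a Wick rule, deduce loop equations, and prove that these have a unique solution. This route was recently followed for the bulk spectrum of random graphs [9, 10]. The new part is the proof of the Wick rule on a fixed finite-dimensional lattice.

We work on $(\mathbb Z/L\mathbb Z)^d$ with $L$ even and $V=L^d=2n$, and write $N=N_c$. Even sites are denoted by $x$, odd sites by $y$, arbitrary sites by $r$, and links by $e=(x,y)$. Twice the staggered Dirac operator, antiperiodic in all directions, is

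$$D=\begin{pmatrix}0&T\\-T^\dagger&0\end{pmatrix},\qquad T_e\equiv T_{xy}=\pm U_{xy}.\tag{1}$$

Its eigenvalues are $\pm2i\lambda_j$ with $0\le\lambda_1\le\lambda_2\le\cdots$, and we put $\zeta_j=V\lambda_j$. For $N_f$ staggered fields, the average $\mathbb E$ is taken with Haar measure and the weight

$$\rho\propto|\det T|^{2N_f}e^{-S_W},\qquad S_W=-\beta_W\sum_{\rm plaquettes}{\rm Re\,Tr}\,U_p,\qquad\beta_W\ge0.\tag{2}$$

For $N=2$ an antiunitary $J$ with $J^2=-1$ commutes with all links, and the eigenvalues come in degenerate pairs. For staggered quarks this group is therefore in the symplectic class [11]. We set $b=2$ for $N=2$ and $b=1$ for $N\ge3$, and define $\beta=2b$ and $\alpha=bN_f+b-1$. In microscopic units, the joint density of [4] for $M$ eigenvalues, $bN_f$ flavors and no zero modes is proportional to

$$\prod_{j<k}|\zeta_j^2-\zeta_k^2|^\beta\prod_j\zeta_j^{2\alpha+1}e^{-\beta\Sigma^2\zeta_j^2/8M}.\tag{3}$$

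Its limit for $M\to\infty$ is the Bessel point process, which we call $\mathcal B_\Sigma$. By $\mathcal B_0$ we mean that all $\zeta_j=\infty$.

**Theorem.** *Let $d\ge3$, $N\ge2$, $N_f\ge3$ and $\beta_W\ge0$. Every sequence $L\to\infty$ has a subsequence along which the $\zeta_j\in[0,\infty]$, with each pair counted once for $N=2$, converge jointly in law to $\mathcal B_\Sigma$ with a random $\Sigma\in[0,\infty)$.*

In particular, whenever such eigenvalues exist, their ratios follow random matrix theory with no free parameter. The proof consists of five statements (A)-(E), followed by the Wick rule and the loop equations.

Inner products $(\cdot,\cdot)$ and norms $\|\cdot\|_p$ of fields are averages over a sublattice, and $|\cdot|$ is the Hilbert-Schmidt norm. Constants $C$ do not depend on $L$. We choose orthonormal modes with $Tv_j=(\zeta_j/n)u_j$, paired by $J$ if $N=2$. Let $G=T^{-1}$, let $S_z=(z/n+D)^{-1}$, and let $\Gamma_z$ be the odd-even block of $S_z$. Then

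$$G(y,x)=\sum_j\frac{v_j(y)u_j(x)^\dagger}{\zeta_j},\qquad S_z(x,x)=\sum_j\frac{z\,u_j(x)u_j(x)^\dagger}{\zeta_j^2+z^2},$$
$$(G-\Gamma_z)(y,x)=\sum_jg_z(\zeta_j)v_j(y)u_j(x)^\dagger,\qquad g_z(\zeta)=\frac{z^2}{\zeta(\zeta^2+z^2)}.\tag{4}$$

We also use $P_z=\sum_j\log(1+z^2/\zeta_j^2)$ and the Ward identity

$$\frac1n\sum_{r'}|S_z(r',r)|^2=\frac1z{\rm Tr}\,S_z(r,r).\tag{5}$$

Everything below also holds with the two sublattices interchanged.

**(A)** *For all $x,y$, all $z>0$, and all real $f$ supported on odd sites with zero sum,*

$$\mathbb E|G(y,x)|^6\le C,\qquad\mathbb E\,e^{N_fP_z}\le e^{Cz},\tag{6}$$
$$\mathbb E\sum_{j,k}\frac{|\sum_yf_y\,v_j(y)^\dagger v_k(y)|^2}{(\zeta_j^2+1)(\zeta_k^2+1)}\le C\sum_rf_r\,[(-\nabla^2)^{-1}f]_r.\tag{7}$$

The proof uses reflection positivity [12], which was applied at infinite coupling in [8]. Cut the torus into halves by two parallel planes between sites, with reflection $\theta$, and gauge the crossing links to 1. The signs in $D$ have product $-1$ around each plaquette and each straight loop. This determines them up to sign changes of the fields. For a mass $m\ge0$ we may therefore write

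$$m+D=\begin{pmatrix}A&E\\-E&A'^\dagger\end{pmatrix}.$$

Here $A$ depends on the links $U$ of one half, $A'$ is the same matrix for the reflected links $U'$ of the other half, and $E$ projects on the boundary sites. By the Cauchy-Binet formula, the determinant is a sum of minors of $A$, with boundary rows and columns deleted, each multiplied by the conjugate of the same minor of $A'$. This remains true in the presence of on-site sources. Hence, for gauge invariant polynomials $F,F'$ in the on-site quark bilinears of one half,

$$\langle F\,\theta F'\rangle=\int dU\,dU'\,k(U,U')\sum_\omega[F\omega]_U\,\overline{[F'\omega]_{U'}}.\tag{8}$$

The bracket is the Grassmann integral over one half, and $\omega$ runs over the monomials in the boundary variables. The map $\theta$ is antilinear and sends $\bar\chi_a\chi_{a'}(r)$ to $\bar\chi_{a'}\chi_a(\theta r)$. The kernel $k$ is positive because $\beta_W\ge0$, so (8) is a positive form.

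The chessboard estimate [12] now gives $|\langle\prod_{r\in I}O_r\rangle|\le\langle\prod_rO_r\rangle^{|I|/V}$ for gauge invariant on-site polynomials with $\theta O_r=O_{\theta r}$. If $O$ has bounded coefficients, the right side is at most $C^{|I|}$ at $m=0$. Indeed, the unnormalized integral is at most $C^V$. The partition function is at least $C^{-V}$, because $|\det T|\ge C^{-V}$ at $U=1$, and a polynomial of bounded degree in each link is bounded by $C^V$ times its $L^2$ norm.

The first bound in (6) follows by taking for $O$ the average over unit color vectors $a$ of $\prod_{i=1}^3(\bar\chi_ia)(a^\dagger\chi_i)$, where $i$ labels flavors. This is the step that needs $N_f\ge3$. The second follows for $m=z/n\le1$ by writing $e^{m\bar\chi\chi}=1+mO$. For $z>n$ we use $P_z\le P_n+2Nz$.

For (7), let $\pi_r=i(-1)^r(\bar\chi_1\chi_1-\bar\chi_2\chi_2)(r)$, so that $\theta\pi_r=\pi_{\theta r}$. Insert a factor $e^{-a\pi_r\pi_{\theta r}}$ in (8) for each crossing link. At each boundary site this replaces the unit matrix in the sum over $\omega$ by $\sum_k(-a)^k\Pi^k\Pi^{\dagger k}/k!$, where $\Pi$ is the matrix of multiplication by $\pi_r$. For a small $a>0$ independent of $L$, this matrix is still positive. Now consider, for real $f$,

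$$Z(f)=\Big\langle\prod_{\langle rr'\rangle}e^{\frac a2(\pi_r-\pi_{r'})^2}\,e^{-\frac a2(\pi_r+f_r-\pi_{r'}-f_{r'})^2}\Big\rangle.$$

On crossing links we write the second factor as a Fourier integral and apply the Schwarz inequality for the modified form. This gives $|Z(f)|^2\le Z(f^+)Z(f^-)$, where $f^\pm$ are the two reflection symmetric extensions of the halves of $f$. As in [12], a maximizer of $|Z|$ with the fewest nonzero gradients must be constant. Thus $|Z(f)|\le1$.

Expanding to second order shows that $\langle(\sum f_r\pi_r)^2\rangle\le a^{-1}\sum f(-\nabla^2)^{-1}f$ if $f$ has zero sum. For $f$ on odd sites and $m=1/n$, the left side is twice the massive average of the sum in (7). By (6), the massless measure is at most $C$ times the massive one. This proves (A).

Three consequences are used repeatedly. First, $\mathbb E\,\#\{\zeta_j\le z\}\le Cz$, so $\mathbb E\sum_{\zeta_j>z}\zeta_j^{-2}\le C/z$. Second, the site average of ${\rm Tr}\,S_z(x,x)$ is at most $P_z/z$, and its moments are bounded uniformly in $z\ge1$. Third, $\|v_j\|_6\le\zeta_j\|G\|_6$.

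Our main tool is to replace one link $T_e$ by $hT_e$ with $h\in SU(N)$. With $\delta=(h-1)T_e$, the propagator becomes

$$G'=G-G(\cdot,x)\,\delta\,(1+G(y,x)\delta)^{-1}G(y,\cdot).\tag{9}$$

We say that $e$ is *resampled* if $h$ has density proportional to $|\det(1+G(y,x)\delta)|^{2N_f}e^{-S_W}$. This preserves (2), and primes will refer to the new configuration. The conditional density of a link is bounded by $C$, since all norms on a finite-dimensional space of polynomials are equivalent.

**(B)** *For every link, $\mathbb E\log(1+|\Gamma_z(y,x)|)\le C$, uniformly in $z$.*

Let $q(h)=\det(T'^\dagger T'+z^2/n^2)$ and $Q=\sup q/q(1)$. By the Remez inequality [13], a polynomial of bounded degree is smaller than $\epsilon$ times its supremum on a set of measure at most $C\epsilon^{1/C}$. Applied in Euler angles, this gives $\mathbb E\log Q\le C$.

Put $A=T_e\Gamma_z(y,x)$. The Schwarz inequality for Gram determinants gives

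$$|\det(1+(h-1)A)|^2=\frac{|\det(T^\dagger T'+z^2/n^2)|^2}{q(1)^2}\le Q.$$

The derivatives of $\det(1+(h-1)A)$ at $h=1$ are therefore $O(\sqrt Q)$. The first derivative along $t\in su(N)$ is ${\rm Tr}\,tA$, which bounds the traceless part $A_0$ of $A=a+A_0$. The second is $(a-a^2){\rm Tr}\,t^2+O(|A_0|(1+|a|+|A_0|))$, which bounds $a$. This proves (B).

We now take the infinite volume limit. The *patch* at an even site is the list of all $T_e$, $G(y,x)$, $u_j(x)$, $v_j(y)$ and all on-site and on-link blocks of $S_z$ ($z$ rational), with positions in $\mathbb Z^d$ measured from that site. Let $\mathcal P$ be the empirical distribution of the $n$ patches. By (A) and (B), the pair $(\zeta,\mathcal P)$ converges in law along a subsequence. We pass to further subsequences when other tight variables are added.

Given the limit, draw independent patches $0,1,2,\ldots$ from $\mathcal P$. They describe the surroundings of independent uniformly chosen sites, and their law is invariant under even translations. The tail bound on $\sum\zeta_j^{-2}$ shows that $P_z$ converges and that (4) holds in the limit, with only finite $\zeta_j$ contributing. The series for $G$ is used only between different patches. Also $\zeta_1>0$, $TG=GT=1$, and $Tv_j=0$ if $\zeta_j<\infty$. Resampling by (9) still preserves the law of $(T,G)$, because it maps bounded continuous functions to bounded continuous functions.

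Let $\mathcal E$ be the event $\zeta_1<\infty$. The $v_j$ with $\zeta_j<\infty$ are an orthonormal basis of a space $\mathcal H\subset L^2(\mathcal P)$. Let $\mathcal V$ be the space of finite linear combinations of *columns* $G(\cdot,x)$, with $x$ in the patches $1,2,\ldots$. It is dense in $\mathcal H$, since it contains independent samples with the nondegenerate covariance $\sum\zeta_j^{-2}v_jv_j^\dagger$. The space $\mathcal W$ is built in the same way from the *rows* $G(y,\cdot)^\dagger$. Because of the sixth moments, lattice averages of products of up to four modes, rows or columns converge to their $\mathcal P$-averages.

In (7), take for $f$ the normalized indicator of the odd sites in a cube of side $\ell$, minus $1/n$. Since $\int d^dk/k^2$ converges at the origin, the right side vanishes as $L\to\infty$ and then $\ell\to\infty$. So for $\psi,\psi'\in\mathcal H$ chosen independently of patch 0,

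$$\text{the mean of }\psi^\dagger\psi'\text{ over an }\ell\text{-cube of patch 0}\ \longrightarrow\ (\psi,\psi')\tag{10}$$

in probability. From here on, statements about the limit hold almost surely. We will also use the following fact: if $a,a'\in\mathbb C^N$ are nonzero, then $a^\dagger ta'\ne0$ for some $t\in su(N)$.

**(C)** *Let $\mathcal U$ be the span of a fixed set of columns, and let $\mathcal U_0$ be the subspace that vanishes on a finite set $Y_0$ in patch 0. Suppose that $\mathcal U_0$ contains a field of nonzero norm. Then the set $Y$ of common zeros of $\mathcal U_0$ is finite. Every $\eta$ supported in $Y$ with $\sum_y\eta(y)^\dagger v(y)=0$ for all $v\in\mathcal U$ has the form $T^\dagger\xi$ with $\xi$ of finite support.*

Let $B_R\supset Y_0$ be the cube of radius $R$, and let $X$ be the set of even sites with all neighbors in $Y$. Consider the restriction map from $\mathcal U$ to a finite set. Under (9) its rank is maximal for almost all $h$. Since resampling preserves the mean rank, the rank is also maximal at $h=1$.

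At a point of maximal rank, the derivative of a matrix maps its kernel into its range. For a relation $\eta$ supported in $Y\cap B_R$, put $\xi=G^\dagger\eta$. Then (9) gives

$$\xi(x)^\dagger\,t\,T_e\,v(y)=0$$

for all links, all $t$ and all $v\in\mathcal U_0$. Therefore $\xi$ is supported in $X$, and $T^\dagger\xi=\eta$. It remains to show that $Y$ is finite.

There are at least $N|Y\cap B_R|-N|Y_0|$ independent relations, and each is determined by $\xi$ on $X\cap B_{R+1}$. Hence $|Y\cap B_R|\le|X\cap B_{R+1}|+|Y_0|$. All links that leave $X\cup Y$ start in $Y$. The number starting in $B_R$ is at most

$$2d\,\big(|Y\cap B_R|-|X\cap B_{R-1}|\big)\le2d\,\big(|X\cap(B_{R+1}\setminus B_{R-1})|+|Y_0|\big).\tag{11}$$

For $F_R=|(X\cup Y)\cap B_R|$, the isoperimetric inequality then gives $F_R^{1-1/d}\le C(F_{R+1}-F_{R-1}+|Y_0|)$. If $Y$ is infinite, this implies $F_R\ge R^d/C$ for large $R$, whereas (11) is $O(R^{d-1})$. The $\ell$-cubes on which $\mathcal U_0$ vanishes then have lower density at least $1/C$, for every $\ell$.

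On the other hand, fix $K$. By (10), the probability that some field of nonzero norm in the span of the first $K$ columns vanishes on a given $\ell$-cube tends to zero. Fatou's lemma gives a contradiction, and (C) follows.

If $\xi$ has finite support and $x$ is extremal in that support in the direction $\pm\hat\mu$, then $T^\dagger\xi\neq0$ at $x\pm\hat\mu$. So $T^\dagger\xi$ cannot be supported on exactly one site. Applying (C) with $Y_0$ empty, we find that the matrix $G(\cdot,x)$ either has zero norm or vanishes nowhere in the other patches. On $\mathcal E$ the second case occurs for sites in infinitely many patches. Then no $G(y,\cdot)$ has zero norm, and the same alternative for rows gives

$$G(y,x)\ne0\quad\text{on }\mathcal E,\text{ for all }x,y\text{ in different patches.}\tag{12}$$

Next we show that microscopic eigenvalues force a nonzero valence condensate at every site.

**(D)** $\displaystyle\lim_{\eta\to0}\ \limsup_{z\to\infty}\ \mathbb P\big(\mathcal E,\ {\rm Tr}\,S_z(x,x)<\eta\big)=0.$

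The idea is that otherwise the fermion determinant would have low degree in a large set of links. It would then nearly factorize in most of them, as in the Efron-Stein bound [14], and this contradicts (12).

At finite $L$, choose $K$ independent uniform links $e_i=(x_i,y_i)$. With probability tending to one, no two lie in a common plaquette. Given all other links, their law is proportional to $|F|^2\prod d\nu_i$. Here $F=\det T^{N_f}$, and each $\nu_i$ is a probability measure with Haar density between $1/C$ and $C$. In $L^2(\prod\nu_i)$, let $\Pi_{i,p}$ project the $i$th variable on a function $p$, and put

$$\gamma_i=\min_p\|(1-\Pi_{i,p})F\|^2/\|F\|^2.$$

For $K=2$, $\gamma_1$ is a continuous function of finitely many entries of $T$ and $G$. If it vanishes in the limit, $F$ factorizes. The mixed derivative of $\log F$ then vanishes, which means

$${\rm Tr}\,\big[t\,T_{e_1}G(y_1,x_2)\,t'\,T_{e_2}G(y_2,x_1)\big]=0$$

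for all traceless $t,t'$. Taking $t'$ generic among traceless matrices of rank one shows that one of the two propagators is zero. On $\mathcal E$ this is excluded by (12). The conditional mean of this two-link quantity is at most $\gamma_1$ for $K$ links. So Markov's inequality gives, for every $R_0$,

$$\lim_{\tau\to0}\ \sup_{K\ge2}\ \limsup_L\ \mathbb P(\zeta_1\le R_0,\ \gamma_1\le\tau)=0.\tag{13}$$

Now let $K=\lceil z/\epsilon\rceil$ and $I=\{i:{\rm Tr}\,S_z(x_i,x_i)<\eta\}$. Define block matrices $\mathbf G_{ij}=G(y_i,x_j)$ and $\boldsymbol\delta={\rm diag}(\delta_i)$. Let $\mathbf E$ be $\mathbf G-{\rm diag}\,\Gamma_z(y_i,x_i)$ with the block columns outside $I$ set to zero. Up to a constant factor, $F$ is the value at $s=1$ of

$$\det\big(1+\boldsymbol\delta(\mathbf G-\mathbf E+s\mathbf E)\big)^{N_f}=\sum_ks^kF_k.$$

With this normalization $F=1$ at $\boldsymbol\delta=0$, so $\|F\|\ge C^{-K}$. Expand each determinant by columns. In a term of $F_k$, all but at most $k$ of the links $i\in I$ enter only through the factor $p_i=\det(1+\delta_i\Gamma_z(y_i,x_i))^{N_f}$. Thus $F_k$ lies in the spectral subspace $\mathcal N\le k$ of

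$$\mathcal N=\sum_{i\in I}(1-\Pi_{i,p_i}).$$

To bound $F_k$, let $\Lambda(A)=\sum\log(1+\sigma_i)$, where $\sigma_i$ are the singular values of $A$. Then $|\det(1+A)|\le e^{\Lambda(A)}$, and $\Lambda$ is subadditive by Rotfel'd's theorem [15]. Split $\mathbf E$ into the contribution of $G-\Gamma_z$ and the off-diagonal blocks of $\Gamma_z$. For the first we use (4), Jensen's inequality and the bound on the counting function. For the second we use (5) and $\Lambda(A)\le\sqrt{NK}\,|A|$. This gives

$$\mathbb E\,\Lambda(4R\mathbf E)\le C\int_0^\infty\log\big(1+4RKg_z(\zeta)\big)d\zeta+CRK\sqrt{\eta/\epsilon}\le CK\Big(R^{1/3}\epsilon^{2/3}+R\sqrt{\eta/\epsilon}\Big).$$

The same splitting at $z=K$, with (B) for the diagonal blocks, gives $\mathbb E\,\Lambda(2\mathbf G)\le CK$.

For any $R\ge2$ we can thus choose $\epsilon$, and then $\eta$, so that $\mathbb E[\Lambda(2\mathbf G)+\Lambda(4R\mathbf E)]\le CK$ with $C$ independent of $R$. Given $\tau>0$, Cauchy's estimate on $|s|=R$ yields $|F_k|\le R^{-k}e^{CK/\tau}$ with probability at least $1-\tau$. For $R$ large, depending only on $\tau$, we then have $\|\sum_{k>\tau K}F_k\|\le2^{-K}\|F\|$. Consequently

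$$\sum_{i\in I}\gamma_i\le\frac{(F,\mathcal NF)}{\|F\|^2}\le\tau K+1.$$

Hence $\limsup_L\mathbb E[\gamma_1;\,1\in I]\le2\tau+1/K$. Together with (13), this proves (D).

On $\mathcal E$ the space $\mathcal H$ is therefore infinite-dimensional, since otherwise $S_z(x,x)\to0$ by (4). We can now apply (C) to $\mathcal U=\mathcal V$, with $Y_0$ the neighbors of a site $x$. The remark on extremal points shows that $\xi$ is supported at $x$. Thus the only relation is the Dirac equation:

$$\big\{(T_{xy}v(y))_{y\sim x}:\ v\in\mathcal V\big\}=\Big\{(a_y)_{y\sim x}:\ \sum_ya_y=0\Big\}.\tag{14}$$

We consider two kinds of composite fields, with $v\in\mathcal V$ and $w_i\in\mathcal W$:

$$\phi_0(y)=\sum_{x\sim y}T_e^\dagger\,q\big(w_1(x),w_2(x),T_ev(y)\big),\qquad\phi_0(y)=\sum_{x\sim y}B_e\,w_1(x).\tag{15}$$

Here $q$ is a real-trilinear map into $\mathbb C^N$. The matrix $B_e$ is a bounded Lipschitz function of the links near $e$ and of $\Gamma_{z_L}(y,x)$, for some sequence $z_L\to\infty$; we add $\Gamma_{z_L}$ to the patches. In both cases $\|\phi_0\|_2$ is tight. Let $\phi$ be the projection of $\phi_0$ on $\mathcal H$. It is defined first for individual rows and columns and their multiples by $i$, and then by multilinearity. Although this projection is nonlocal, it has a local property.

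**(E)** *On $\mathcal E$, if $v(y)=0$ and $w_1(x)=w_2(x)=0$ for a link $e=(x,y)$ of patch 0, then $\phi(y)=0$.*

At finite $L$, let $c_j=(v_j,\phi_0)$ and $\psi=(z/n)S_z\phi_0$. Then

$$\psi(y)=\sum_j\frac{z^2c_j\,v_j(y)}{\zeta_j^2+z^2},\qquad\psi(x)=-\sum_j\frac{z\zeta_jc_j\,u_j(x)}{\zeta_j^2+z^2}.$$

Let $L\to\infty$ and then $z\to\infty$. Since $\sum|c_j|^2$ is tight, dominated convergence gives $\psi(y)\to\phi(y)$ and $\psi(x)\to0$ in probability. This holds for individual rows and columns because $e$ is chosen independently of them. By multilinearity it holds uniformly for bounded combinations of the first $K$ rows and columns, even if the coefficients depend on patch 0.

Resample $e$. The new configuration has the same law, so $\psi'(x)\to0$ as well. Now take combinations that vanish on $e$. By (14), evaluation at $x$ and at $y$ is onto for large $K$, so every such combination in the limit is approximated by ones that vanish exactly at finite $L$.

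By (9), these fields are not changed by the resampling. For the first field in (15) this gives $\phi_0'=\phi_0$. For the second, the resolvent identity and (5) show that the link average of $|\Gamma'_{z_L}-\Gamma_{z_L}|$ is $O(1/z_L)$ in probability. Hence $\|\phi_0'-\phi_0\|_2\to0$. The effect on $\psi'(x)$ is at most $(z\,{\rm Tr}\,S_z'(x,x))^{1/2}\|\phi_0'-\phi_0\|_2$, which vanishes as $L\to\infty$. In both cases the resolvent identity gives

$$\psi'(x)-\psi(x)=-S_z'(x,x)\,\delta\,\psi(y)+S_z'(x,y)\,\delta^\dagger\psi(x)+o(1).$$

By (B), the $2N\times2N$ blocks of $S_z$ and $S_z'$ on $e$ have limits in law $S$ and $S'$ along a sequence $z\to\infty$. They satisfy $(1+S(D'-D))S'=S$. We conclude that $S'(x,x)\,\delta\,\phi(y)=0$ for almost all $h$. Expanding at $h=1$ gives $S(x,x)\,t\,T_e\phi(y)=0$ for all $t$. Since $S(x,x)\ne0$ by (D), statement (E) follows.

We now derive the Wick rule on $\mathcal E$. Fix three neighbors of $y$. By (14) for $\mathcal W$, each $w$ is a sum of three fields, each vanishing at two of these neighbors. Any two such fields have a common zero among the three. For the second field in (15), (E) therefore gives $\phi=0$.

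For the first field it gives $\phi(y)=0$ whenever $v(y)=0$, with no condition on $w_1,w_2$. For fixed $w_1,w_2$ we thus have $\phi(y)=H(y)v(y)$ for all $v\in\mathcal V$, with $H(y)$ a real-linear map of $\mathbb C^N$. Since $T\phi=0$, (14) shows that $T_{xy}H(y)T_{xy}^{-1}$ is the same for all $y\sim x$. So $H$ is covariantly constant and commutes with the plaquette holonomies.

Two such holonomies have a joint density, and almost every pair of elements generates a dense subgroup of $SU(N)$ [16]. Hence $H$ commutes with $SU(N)$. If $q$ is complex linear in $v$, then $H$ is a number. If $q$ is antilinear in $v$ and $N\ge3$, then $H=0$, because the center contains a non-real element. By (10), $\phi=Hv$ holds in $\mathcal H$.

Let ${\rm Av}$ denote the $\mathcal P$-average of the sum over the $2d$ links at a site. It includes a sum over an orthonormal basis of $su(N)$ when $t$ occurs. Apply the preceding argument on both sublattices, and use the density of $\mathcal V$ and $\mathcal W$. It follows that every link average that is sesquilinear in $w_1(x),w_2(x)$ and in $T_ev_1(y),T_ev_2(y)$ is a multiple of the product of the two inner products. For $Y_{jk}=u_j(x)^\dagger tT_ev_k(y)$ we obtain

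$${\rm Av}\,Y_{jk}\overline{Y_{lm}}=c\,\delta_{jl}\delta_{km},\qquad{\rm Av}\,Y_{jk}Y_{lm}=c\,J_{jl}J_{km}.\tag{16}$$

For $N\ge3$ we put $J_{jl}=0$. For $N=2$, $J_{jl}=(u_j,Ju_l)=(v_j,Jv_l)$ is real and antisymmetric, and the second formula follows from the first because $J$ conjugates $Y$. The random constant $c$ is positive by (14).

Put $\Delta_z=T_e(G-\Gamma_z)(y,x)$. By the same rule, ${\rm Av}|\Delta_z-\Delta_{z'}|^2$ is a constant times $\sum_j(g_z-g_{z'})^2(\zeta_j)$. So $\Delta_z$ and $\Gamma_z(y,x)$ have limits $\Delta_\infty$ and $\Gamma_\infty$ in $L^2(\mathcal P)$, corresponding to $g_\infty(\zeta)=1/\zeta$. Choose $z_L$ growing so slowly that $\Gamma_{z_L}$ converges to $\Gamma_\infty$. Then the result $\phi=0$ for the second field in (15) gives

$${\rm Av}\,{\rm Tr}(B_e\Delta_z)=0.\tag{17}$$

By truncation this also holds if $B_e$ is linear in $\Gamma_\infty$.

We turn to the loop equations. A primed sum counts each degenerate pair once. With $\mu=z^2$, $\mu_l=z_l^2$ and $k\ge0$, let

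$$W(\mu)={\sum_j}'\frac1{\zeta_j^2+\mu},\qquad\Psi=\exp\Big(-\sum_{l=1}^kP_{z_l}\Big).$$

The variables $b\mu W(\mu)^2$ are bounded in $L^2$ for $\mu\ge1$. Let $\kappa\ge0$ be a weak limit as $\mu\to\infty$. Outside $\mathcal E$ we have $\kappa=0$, and we set $c=1$.

Both $\kappa$ and $c$ are unchanged when a link is resampled. For $\kappa$, note that it is an almost sure limit of convex combinations of the $b\mu W^2$ with $\mu\to\infty$. The counting function changes by at most $N$, so $zW$ changes by $O(1/z)$. For $c$, evaluate the first form in (16) on fields $w,v$ of nonzero norm that vanish on the link. These fields are unchanged, and so are $\mathcal E$ and $c$.

Let $\partial$ be the derivative along $T_e\to e^{st}T_e$, and let $A=T_eG(y,x)$. Then

$$\partial P_z=-2{\rm Re\,Tr}\,t\Delta_z,\qquad\partial\log\rho=2N_f{\rm Re\,Tr}\,tA-\partial S_W,$$
$$\partial^2P_z=2{\rm Tr}\big[S_z(x,x)\,tT_eS_z(y,y)T_e^\dagger t^\dagger\big]+2{\rm Re\,Tr}\big[2tAt\Delta_z-t\Delta_zt\Delta_z-t^2\Delta_z\big].\tag{18}$$

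At finite $L$, let $X$ be a bounded function of the resampled configuration. Given the other links it is independent of $T_e$, so partial integration gives

$$\mathbb E\Big[X\,\Psi\Big(\partial^2P_z+\partial\log\rho\;\partial P_z-\sum_l\partial P_{z_l}\,\partial P_z\Big)\Big]=0.\tag{19}$$

By (4), $|S_z(x,x)|$, $|S_z(y,y)|$ and $|\Delta_z|$ are at most $z(\|G(\cdot,x)\|_2^2+\|G(y,\cdot)\|_2^2)$. The integrand is thus bounded in $L^{3/2}$, and (19) passes to the limit. There we may take for $X$ any bounded function of $(c',\kappa')=(c,\kappa)$.

Sum (19) over $t$ and over the links at a site, and average over patch 0. Substitute $A=T_e\Gamma_\infty+\Delta_\infty$. The terms containing $\Gamma_\infty$, $\partial S_W$ or $t^2\Delta_z$ vanish by (17). This is how the gauge action drops out. With $g\cdot g'=\sum_j'g(\zeta_j)g'(\zeta_j)$, the other terms follow from (16):

$${\rm Av}\,{\rm Tr}\big[S_z(x,x)\,tT_eS_z(y,y)T_e^\dagger t^\dagger\big]=cb^2\mu W^2,$$
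$${\rm Av}\,{\rm Tr}\,t\Delta_zt\Delta_{z'}=-cb(b-1)\,g_z\cdot g_{z'},\qquad{\rm Av}\,\partial P_z\,\partial P_{z'}=2cb^2\,g_z\cdot g_{z'}.$$

The last two extend to $z'=\infty$. Using $g_\infty\cdot g_z=W(0)-W$ and $g_z\cdot g_z=W(0)-W+\mu\,dW/d\mu$, we find that the expression in parentheses in (19) averages to $2cb\,(\mathcal R(\mu)-\mathcal R(0))$, where

$$\mathcal R(\mu)=b\mu W^2+(b-1)\mu\frac{dW}{d\mu}+\alpha W+b\sum_l{\sum_j}'\frac{\mu_l}{(\zeta_j^2+\mu_l)(\zeta_j^2+\mu)}.$$

Since $c>0$, it can be absorbed in $X$, by truncation and dominated convergence. Thus $\mathbb E[\Psi\mathcal R(\mu)\,|\,\kappa]$ does not depend on $\mu$. For $\mu\to\infty$ only the first term of $\mathcal R$ survives. We arrive at the loop equations

$$\mathbb E\big[\Psi\,(\mathcal R(\mu)-\kappa)\,\big|\,\kappa\big]=0,\tag{20}$$

which hold for all $\mu,\mu_l\ge0$ by continuity.

These equations determine the spectrum. The function $\psi_k(\mu_1,\ldots,\mu_k)=\mathbb E[\Psi\,|\,\kappa]$ is symmetric, bounded and continuous on $[0,\infty)^k$, and smooth in the interior. On the boundary it reduces to $\psi_{k-1}$. Setting $\mu=\mu_i$ in (20) and summing over $i$ gives an equation of a type known from Selberg integrals [17],

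$$\Big[\frac1b\sum_i(\mu_i\partial_i^2-\alpha\partial_i)+\sum_{i<l}\frac{\mu_i+\mu_l}{\mu_i-\mu_l}(\partial_i-\partial_l)\Big]\psi_k=k\kappa\,\psi_k,\tag{21}$$

where $\partial_i=\partial/\partial\mu_i$.

Let $f$ be the difference of two such solutions with the same boundary values, and suppose that $f>0$ somewhere. For small $\epsilon>0$, the function $f-\epsilon\sum\mu_i$ has a positive interior maximum. There $\partial_if=\epsilon$ and the Hessian is nonpositive, so the first sum in (21) is negative. Each term of the second sum vanishes if $\mu_i\ne\mu_l$, and equals $\mu_i(\partial_i-\partial_l)^2f\le0$ otherwise. This contradicts $k\kappa f\ge0$.

By induction on $k$, all $\psi_k$ are unique. They are the joint moments of the bounded variables $e^{-P_z}$, so they determine the law of the $\zeta_j$.

It remains to identify the solution. For $\kappa=0$ it is $\psi_k=1$, which is $\mathcal B_0$. For $\kappa=\beta\Sigma^2/8>0$, integrate by parts in (3) along the vector field $\delta\zeta_j^2=\zeta_j^2/(\zeta_j^2+\mu)$. This gives (20) with $\kappa$ replaced by $\kappa(1-\mu W/M)$. For $\Psi=1$ it implies $\mathbb EW\le C\min(1,\mu^{-1/2})$, which gives tightness and controls the tails of all sums. Since $\Psi\le e^{-b\mu_iW(\mu_i)}$, the quantity $\Psi\mathcal R(\mu_i)$ is bounded. Hence the limit $M\to\infty$ satisfies (21). Given $\kappa$, the Dirac spectrum is therefore $\mathcal B_\Sigma$. This completes the proof of the theorem.

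By (6), $W(0)$ has bounded third moment, so its first two moments converge. Expanding (20) to first order in $\mu$ and $\mu_1$ gives, along the subsequence,

$$\lim\mathbb E{\sum_j}'\frac1{V^2\lambda_j^2}=\frac{\beta\,\mathbb E\Sigma^2}{8\alpha},\qquad\lim\mathbb E\Big({\sum_j}'\frac1{V^2\lambda_j^2}\Big)^2=\frac{\beta^2(\alpha+b-1)\,\mathbb E\Sigma^4}{64\,\alpha(\alpha-1)(\alpha+b)}.\tag{22}$$

The first formula is the sum rule of [4], now derived in the gauge theory. Its left side is the limit of $(2bn^2)^{-1}\sum_{x,y}\langle\pi_x\pi_y\rangle$. So $\Sigma>0$ has positive probability exactly when the pion field has long-range order.

The two formulas together give the variance of $\Sigma^2$. If these two sum rules take their random matrix values for a single number $\Sigma$, the variance vanishes. The entire microscopic spectrum then converges to $\mathcal B_\Sigma$, with no mixture and no subsequence. This is the converse of the implication checked in [4].

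In conclusion, lattice QCD with at least three massless staggered fields has either no eigenvalues of order $1/V$ or the eigenvalues of chiral random matrix theory. This includes $SU(3)$ in four dimensions at any fixed coupling. The theorem does not say at which couplings chiral symmetry is broken; simulations find breaking at strong coupling unless the number of flavors is very large [18]. We have also not shown that $\Sigma$ is nonrandom, which should fail where phases coexist. One or two staggered fields, adjoint quarks and the continuum limit are not covered.
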